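# The failure of convexity in Teichmüller space: extremal length, balls and convex hulls

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal T=\mathcal T_g$ be the Teichmüller space of a closed surface of genus $g\ge2$. Let $E_F:\mathcal T\to(0,\infty)$ be the extremal length of a nonzero measured foliation $F$. The sublevel sets of $E_F$ are called *horoballs*. A set is *convex* if it contains the Teichmüller segment between any two of its points. The *convex hull* of a set is the smallest convex set containing it.

**Previous results.**

- Lenzhen and Rafi [LR] showed that $E_F$ is quasi-convex up to a multiplicative constant along Teichmüller geodesics, but not always convex. Kim, Wan and Zhang [KWZ] recently extended the quasi-convexity to harmonic map energies.
- Fortier Bourque and Rafi [FR] showed that some $E_F$ has a local maximum along some Teichmüller geodesic. Hence some horoballs and some balls are not convex.
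- Sagman [S] showed that for every Finsler metric with $C^2$ geodesics in all directions, some $E_F$ has negative second derivative at some point of some geodesic. He raised the problem of obtaining a local maximum in this setting, and asked whether horoballs of small level are convex.
- Masur asked whether the convex hull of a finite set is always compact; see [FR, §1].

**New results.** The first theorem strengthens Sagman's theorem from one point to every point, and from a negative second derivative to a nondegenerate local maximum.

**Theorem A.** *For every $g\ge 2$ and every $X\in\mathcal T$ there is a complex line in $T_X\mathcal T$ with the following property. For every $C^2$ path $\gamma$ with $\gamma(0)=X$ and $\gamma'(0)$ a nonzero vector in this line, there is $F$ such that $E_F$ is real analytic near $X$ and*
$$(E_F\circ\gamma)'(0)=0,\qquad (E_F\circ\gamma)''(0)<0 .$$

This applies to geodesics of every metric in Sagman's class and of every affine connection. The inequality $E_F(\gamma(0))>\max E_F(\gamma(\pm\epsilon))$ is open in $F$. So it also holds for some simple closed curve, and for some $F$ with $E_F$ real analytic on all of $\mathcal T$.

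The other theorems concern the Teichmüller metric.

**Theorem B.** *For $g\geq 2$, no open or closed Teichmüller ball of positive radius is convex.*

It is remarked in [FR] and [S] that small balls are convex by Whitehead's theorem. That theorem requires a smooth norm whose square has positive definite Hessian. The Teichmüller norm does not satisfy this hypothesis, and Theorem B shows that the conclusion fails too.

**Theorem C.** *For $g\geq 2$, every $F$ and every $c>0$, the function $E_F$ is unbounded on the convex hull of $\{E_F<c\}$. In particular, no horoball is convex.*

**Theorem D.** *For all sufficiently large $g$, there is a finite subset of $\mathcal T_g$ whose convex hull is all of $\mathcal T_g$. Consequently, every function on $\mathcal T_g$ that is convex along Teichmüller geodesics is constant.*

Theorem C answers Sagman's question on horoballs. Theorem D answers Masur's question, in the form stated in [FR], in large genus. We do not settle small genus, nor the version of the question for exactly three points.

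Sections 3–5 prove A and B. Sections 6–7 prove C and D, and are independent of Sections 3–5. Cancelling the acceleration of a path by comparing several differentials is an idea of [S], and logarithmic cut-offs are used for a similar purpose in [MSS]. Geodesics obtained by gluing degenerating flat surfaces appear in [FR].

## 2. Standard facts

Identify $T_X^*\mathcal T$ with the space of holomorphic quadratic differentials, with norm $\|q\|=\int|q|$. Let $F(q)$ be the foliation $|\operatorname{Re}\sqrt q|$, so that $E_{F(q)}(X)=\|q\|$. In a holomorphic chart we write $(X,q)=(\tau,\xi)$ and denote the pairing by $\xi\cdot v$. Put $K(Y,Z)=e^{2d(Y,Z)}$. See [GL] for background.

If $X\to Z$ is a marking-preserving quasiconformal map with Beltrami coefficient $\nu$, the Dirichlet principle gives
$$E_{F(q)}(Z)\le J(q,\nu):=\int_X\frac{|q|(1+|\nu|^2)-2\operatorname{Re}(q\nu)}{1-|\nu|^2}.\tag{1}$$
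The right side is the Dirichlet energy of $\operatorname{Re}\sqrt q$ in the conformal structure of $Z$. Since $Z$ depends holomorphically on $\nu$, Cauchy estimates give, locally uniformly,
$$\int q\nu=\xi\cdot(\tau(Z)-\tau(X))+O(\|q\|\,\|\nu\|_\infty^2).\tag{2}$$

We also use three classical formulas:

- Gardiner's formula, $dE_{F(q)}=-2\operatorname{Re}\xi$ at $X$;
- Kerckhoff's formula, $K(Y,Z)=\max_F E_F(Z)/E_F(Y)$ [Ke];
- Minsky's inequality, $i(F,F')^2\le E_FE_{F'}$ [Mi].

If $q$ has simple zeros, then $E_{F(q)}$ is real analytic near $X$; see [S, §2.2].

## 3. A second-order upper bound

Near a double zero of $q$, the natural coordinate $w=\int\sqrt q$ is single valued. Call a holomorphic curve $(X_t,q_t)=(\tau(t),\xi(t))$ through $(X,q)$ a *rel curve* if it only moves double zeros, in the following sense.

There are double zeros $p_j$ of $q$ and holomorphic functions $c_j(t)$ with $c_j(0)=0$. Let $\chi_j$ be any real smooth cut-offs supported in small discs about $p_j$ and equal to $1$ near $p_j$. Then, for small $t$, the flat surface $(X_t,q_t)$ is given by the natural coordinates $w+\sum c_j(t)\chi_j$.

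The velocity of such a curve is represented by $\sum c_j'(t)\bar\partial\chi_j/\sqrt{q_t}$. By Stokes' theorem, $\|q_t\|$ is constant, and the velocity annihilates every differential vanishing at the points $p_j$. Write $n=\tau'(0)$, $\xi=\xi(0)$ and $\eta=\xi'(0)$. Since $\xi(t)\cdot\tau'(t)=0$,
$$\xi\cdot n=0,\qquad \xi\cdot\tau''(0)=-\eta\cdot n.\tag{3}$$

Fix $k\in(0,1)$, and let $Y$ be obtained from $X$ by the Beltrami coefficient $k\bar q/|q|$.

**Lemma 1.** *Let $u$ be either $E_{F(q)}$ or $\|q\|K(Y,\cdot)/K(Y,X)$. Let $\gamma(t)=\tau(0)+tv+\frac12t^2a+o(t^2)$, for real $t$, and put*
$$\alpha=\xi\cdot v,\qquad \beta=\xi\cdot a+\eta\cdot(2v-n).$$
*Then*
$$u(\gamma(t))\le u(X)-2t\operatorname{Re}\alpha-t^2\big(\operatorname{Re}\beta-C|v-n|^2\big)+o(t^2).$$
*The constant $C$ depends only on $k$, the chart, and a compact set of nonzero differentials containing $(X,q)$.*

*Proof.* Fix $\epsilon>0$. Points have zero capacity, so we can choose the cut-offs with $\|d\chi_j\|_{L^2}<\epsilon$. Let $\mu_t$ be the coefficient of the Teichmüller map $X_t\to\gamma(t)$. Let $\nu_t$ be the coefficient of the composite $X\to X_t\to\gamma(t)$. Then $\|\mu_t\|_\infty\le C|\gamma(t)-\tau(t)|$ and $\|\nu_t\|_\infty=O_\epsilon(t)$.

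We have
$$\operatorname{Re}\sqrt q=\operatorname{Re}\sqrt{q_t}-\sum\operatorname{Re}c_j(t)\,d\chi_j.$$
The last sum has $L^2$ norm $O(\epsilon t)$. On $X_t$ it is orthogonal to the harmonic form $\operatorname{Re}\sqrt{q_t}$. Passing from $X_t$ to $\gamma(t)$ changes the inner product of two forms by $O(t)$ times the product of their norms. Hence
$$J(q,\nu_t)\le J(q_t,\mu_t)+O(\epsilon t^2).$$
By (3), $\xi(t)\cdot(\gamma(t)-\tau(t))=t\alpha+\frac12t^2\beta+o(t^2)$. So (2) gives
$$J(q,\nu_t)\le\|q\|-2t\operatorname{Re}\alpha-t^2\operatorname{Re}\beta+Ct^2|v-n|^2+O(\epsilon t^2)+o(t^2).\tag{4}$$
Since $\epsilon$ is arbitrary, (1) proves the lemma for $E_{F(q)}$.

For the second function, normalize $\|q\|=1$. For a unit differential $q'$ on $X$, put
$$\mathcal D(q')=\int\big(|q'|-\operatorname{Re}(q'\bar q/|q|)\big)\ge0.$$
This vanishes only at $q'=q$. Minsky's inequality and (1) give
$$\frac1{E_{F(q')}(Y)}\le E_{F(-q')}(Y)\le K(Y,X)\big(1-c_k\mathcal D(q')\big),\qquad c_k=\frac{2k}{(1+k)^2}.$$
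By Kerckhoff's formula, $u(\gamma(t))\le\max_{q'}(1-c_k\mathcal D(q'))J(q',\nu_t)$. For small $t$ we have $J(q',\nu_t)\ge\frac12$, and therefore
$$u(\gamma(t))\le J(q,\nu_t)+\max_{q'}\Big[-\tfrac{c_k}2\mathcal D(q')+2|t|\,|(q'-q)\cdot v|+O_\epsilon(t^2\|q'-q\|)\Big].\tag{5}$$

Suppose $q'\to q$ and $(q'-q)/\|q'-q\|\to\psi$. Then $\|\psi\|=1$ and $\operatorname{Re}\int\psi\bar q/|q|=0$. Fatou's lemma gives
$$\liminf\frac{\mathcal D(q')}{\|q'-q\|^2}\ge I(\psi):=\frac12\int|q|\,\big(\operatorname{Im}(\psi/q)\big)^2.$$
If $I(\psi)=0$, then $\psi/q$ is a real constant, which the two conditions on $\psi$ exclude. By lower semicontinuity, $I(\psi)$ has a positive lower bound, uniform for $(X,q)$ in a compact set.

Moreover, $I(\psi)$ diverges unless $\psi$ vanishes at every double zero of $q$. In that case $\psi\cdot n=0$. It follows that
$$\|q'-q\|^2=O(\mathcal D(q')),\qquad\limsup_{q'\to q}\frac{|(q'-q)\cdot v|}{\sqrt{\mathcal D(q')}}\le C|v-n|.$$
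The bracket in (5) is thus negative unless $\|q'-q\|=O(t)$, and its maximum is at most $Ct^2|v-n|^2+o(t^2)$. Now apply (4). ∎

## 4. Splitting a zero of order four

Let $\mathcal M\subset T^*\mathcal T$ be the stratum of differentials with one zero of order four and all other zeros simple.

**Lemma 2.** *The projection $\mathcal M\to\mathcal T$ has a local holomorphic section near every $X$.*

*Proof.* For $g=2$, take the square of an abelian differential vanishing at a Weierstrass point.

For $g\ge3$, choose a non-Weierstrass point $p$. We claim that $2K_X-4p$ is nonspecial and base-point free. For $g\ge4$, its degree is at least $2g$. For $g=3$, failure would give $4p+x\sim K_X+y$ for some points $x,y$. As $y$ is a base point of $|K_X+y|$, we would have $y\in\{p,x\}$. Then $K_X-3p$ would be effective, a contradiction.

Bertini's theorem now gives a differential in $\mathcal M$ on $X$. Nonspeciality lets it extend to nearby pointed surfaces. ∎

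Near its multiple zero, $m\in\mathcal M$ has the form $\zeta^4d\zeta^2$, where $\zeta$ depends locally holomorphically on $m$. For small $(s,b)\in\mathbb C^2$, consider $(z^4-2sz^2+b)\,dz^2$ on a fixed disc. Near the boundary it has the odd natural coordinate
$$w=\frac{z^3}3-sz-\frac{e}{z}-\frac{se}{3z^3}+O(z^{-5}),\qquad e=\frac{b-s^2}2.$$
Glue this disc into $m$ by $\zeta=(3w)^{1/3}\approx z$. This defines a holomorphic map
$$\iota(m,s,b)=(\tau,\xi)\in T^*\mathcal T,\qquad\iota(m,0,0)=m.$$

A variation of $(s,b)$ has Kodaira–Spencer cocycle $(\delta w/w_z)\partial_z$ on the gluing annulus. It pairs with $\psi\,dz^2$ to give $\kappa$ times the coefficient of $z^{-1}$ in $\psi\,\delta w/w_z$, where $\kappa\neq0$ is a universal constant.

In particular, at $s=b=0$ the vector $\tau_s$ is the nonzero functional $\psi\mapsto-\kappa\psi(0)$. For fixed $m$, taking $\psi=w_z^2$ gives
$$\xi\cdot d\tau=\kappa\big(\tfrac23s\,de-\tfrac43e\,ds\big)=\tfrac\kappa3(s\,db-2b\,ds).$$
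Taking the exterior derivative yields
$$\xi_s\cdot\tau_b-\xi_b\cdot\tau_s=\kappa.\tag{6}$$

We use the two tangent families
$$\iota_+(m,s)=\iota(m,s,s^2),\qquad\iota_-(m,s)=\iota(m,s,0).$$
They have the following flat descriptions.

- For $\iota_+$ we have $w=z^3/3-sz$. The disc is a triple cover of a region in the $w$-plane, branched over $\pm\frac23s^{3/2}$.
- For $\iota_-$ we have $w=x^{3/2}/3$ with $x=z^2-2s$. The disc is a double cover of a region in a fixed cone, branched over $x=-2s$.

In both cases, varying $s\ne0$ only moves the branch points, which are double zeros. So both families are rel curves near every $s\neq0$. Their derivatives are
$$(n_+,\eta_+)=(\tau_s+2s\tau_b,\ \xi_s+2s\xi_b),\qquad(n_-,\eta_-)=(\tau_s,\xi_s).\tag{7}$$

Given $X$, choose $m_0\in\mathcal M$ over $X$ on a section from Lemma 2. The implicit function theorem gives a holomorphic $m(s,b)$, with $m(0,0)=m_0$, such that $\iota(m(s,b),s,b)$ lies over $X$. We obtain two families of differentials on $X$:
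$$q_\pm(s)=\iota_\pm(m_\pm(s),s),\qquad m_+(s)-m_-(s)=O(s^2).\tag{8}$$

### Proof of Theorem A

Take the line spanned by $\tau_s(m_0,0,0)$. Let $v=\gamma'(0)=\lambda\tau_s$ with $\lambda\ne0$, and let $a=\gamma''(0)$.

Apply Lemma 1 at $q_\pm(s)$, using the rel curves $t\mapsto\iota_\pm(m_\pm(s),s+\lambda t)$. Then $|v-n|=O(s)$, and the quantities $\alpha_\pm(s)$, $\beta_\pm(s)$ are holomorphic near $s=0$. By (6)–(8),
$$\beta_+(s)-\beta_-(s)=2\lambda^2s(\xi_b\cdot\tau_s-\xi_s\cdot\tau_b)+O(s^2)=-2\kappa\lambda^2s+O(s^2).$$
So one of the two families satisfies $|\beta(s)|\ge c|s|$ near $0$, for some $c>0$. Call this family $q(s)$.

We claim that $\alpha(s)=O(s^2)$. Write $q(s)=(\zeta^4+s\psi(s,\zeta))d\zeta^2$. For $s\neq0$ it has a multiple zero $\zeta_s$ tending to $0$. There $4\psi=\zeta_s\psi_\zeta$, so $\psi(0,0)=0$. Since $v$ is a multiple of evaluation at $\zeta=0$, the claim follows.

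Thus $\alpha/\beta$ is holomorphic and vanishes at $0$. It is therefore purely imaginary at some arbitrarily small $s\ne0$. For such $s$, multiply the differentials of the rel curve by the unit complex number that makes $\beta$ positive. Then $\operatorname{Re}\alpha=0$, and the resulting differential $q$ satisfies
$$E_{F(q)}(\gamma(t))\le\|q\|-(c|s|-C|s|^2)t^2+o(t^2).$$
Fix $s$ so small that $c|s|>C|s|^2$.

It remains to arrange simple zeros. Fix $\epsilon$ in (4) so small that $J(q,\nu_t)\le\|q\|-c't^2$ for some $c'>0$ and all small $t$. If $\operatorname{Re}(q'\cdot v)=0$, then (1) and (2) give
$$E_{F(q')}(\gamma(t))\le J(q',\nu_t)\le\|q'\|-c't^2+O(\|q'-q\|t^2).$$
Differentials with a multiple zero form a complex hypersurface. So the real hyperplane $\operatorname{Re}(q'\cdot v)=0$ contains differentials $q'$ with simple zeros arbitrarily close to $q$. Take $F=F(q')$. ∎

## 5. Proof of Theorem B

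Geodesics extend and depend continuously on their data. So the interior and closure of a convex set are convex. Suppose, then, that the open and closed balls with centre $Y$ and radius $\frac12\log\frac{1+k}{1-k}$ are both convex. We apply Lemma 1 at two nearby points of the sphere, inside the Teichmüller disc joining them.

**Step 1: the two points.** Let $G$ act on differentials by postcomposing natural coordinates with $w\mapsto w-k\bar w$. It sends differentials on $Y$ to pairs $(X,q)$ with $X$ on the sphere, related to $Y$ as in Lemma 1. It acts smoothly on $\mathcal M$, being linear in period coordinates.

Following the branch points in the flat descriptions of $\iota_\pm$ gives
$$G\iota_\pm(m,s)=\iota_\pm(Gm,S_\pm),\qquad S_\pm=s(1\mp k\omega)^{2/3},\qquad\omega=\bar s^3/|s|^3.$$
The powers are principal, by continuity in $k$. Put $\Delta=S_+-S_-$, and note that $|\Delta|\asymp|s|$.

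Take the families (8) on $Y$. For real $|\lambda|\le\lambda_0$, let $X_+$ and $X_-$ be the surfaces underlying
$$Gq_+(s)\qquad\text{and}\qquad G\big(e^{i\lambda|s|^2}q_-(s)\big).$$
The constant $\lambda_0$ is fixed in Step 2, before we let $s\to0$.

We have $e^{i\theta}\iota_-(m,s)=\iota_-(e^{i\theta}m,e^{i\theta/3}s)$. So the two differentials above have $\iota$-parameters within $O(s)$ of $(Gm_0,0,0)$, and these parameters differ by $(0,\Delta,0)+O(s^2)$. In particular, $X_+-X_-=\Delta\tau_s+O(s^2)$.

Let $f$ be the Teichmüller disc through $X_\pm$, parametrized on a round disc centred at $0$ so that $f(0)=X_-$ and $f(\Delta)=X_+$. The radius of this disc is $|\Delta|/\tanh d(X_-,X_+)\asymp1$. As $s\to0$, the maps $f$ converge locally uniformly to the unique such Teichmüller disc with derivative $\tau_s$ at $0$.

Put $z_-=0$ and $z_+=\Delta$. Then $f'(z_\pm)=n_\pm+O(s)$. Define
$$\alpha_\pm=\xi_\pm\cdot f'(z_\pm),\qquad\beta_\pm=\xi_\pm\cdot f''(z_\pm)+\eta_\pm\cdot(2f'(z_\pm)-n_\pm).$$
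By (3), $\alpha_\pm=O(s)$.

In $\beta_+-\beta_-$, the terms of (7) involving $\tau_b,\xi_b$ contribute $-2\kappa S_++O(s^2)$, by (6). All other first-order terms come from changing the surgery parameter or the point $z$ by $\Delta$. Thus, for a constant $b_0$ independent of $s$ and $\lambda$,
$$\beta_+-\beta_-=-2\kappa S_++b_0\Delta+o(s).\tag{9}$$

**Step 2: consequences of convexity.** For $|e|=1$, the geodesic through $X_\pm$ with velocity $ef'(z_\pm)$ has acceleration $e^2f''(z_\pm)+O(s)f'(z_\pm)$. The distance to $Y$ cannot have a strict local maximum along it at $X_\pm$. So Lemma 1, with the rel parameter multiplied by $e$, gives
$$\operatorname{Re}(\alpha_\pm e)=0\ \Longrightarrow\ \operatorname{Re}(\beta_\pm e^2)\le O(|s|^2).\tag{10}$$

Put $A_\pm=\alpha_\pm\Delta$. By Kerckhoff's formula, the closed ball lies in the horoball through $X_\pm$ associated with $\xi_\pm$. The chord $[X_-,X_+]$ lies in the closed ball, so Gardiner's formula gives
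$$\operatorname{Re}A_+\le0\le\operatorname{Re}A_-.\tag{11}$$

Let $v_0$ be the velocity at $\theta=0$ of the circle of surfaces underlying $G(e^{i\theta}m_0)$. This circle lies in a Teichmüller disc centred at $Y$, so $\xi\cdot v_0$ is nonzero and purely imaginary. Since $f'(z_\pm)\Delta=X_+-X_-+O(s^2)$,
$$A_\pm/|s|^2=-\lambda\,\xi\cdot v_0+O(1).$$
As $s\to0$, the bound on the last term is independent of $\lambda_0$.

Consider the open set of parameters
$$O=\{\operatorname{Re}(A_+\overline{A_-})>0,\ \operatorname{Im}A_+<0\}.$$
Fix $\lambda_0$ so large that, for all small $s$, one of the values $\lambda=\pm\lambda_0$ lies in $O$ and the other lies outside $\overline O$.

**Step 3: a winding argument.** Let
$$D=(-2\kappa S_++b_0\Delta)\Delta^2/|s|^3=\omega^{-1}h(\omega)\delta(\omega)^2,$$
where
$$\delta=(1-k\omega)^{2/3}-(1+k\omega)^{2/3},\qquad h=-2\kappa(1-k\omega)^{2/3}+b_0\delta.$$
The function $\big(\frac{1+k\omega}{1-k\omega}\big)^{2/3}$ is univalent on $|\omega|<1/k$. So $D$ is holomorphic there, with a simple zero at $0$ and at most one other zero, which is simple.

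Around the unit circle, $\arg D$ therefore increases by $2\pi$ or $4\pi$ if there is no zero on the circle. If there is one, it increases by $3\pi$ on the complementary arc. Going around more than once if necessary, we find $\epsilon\in(0,\pi/2)$ and a compact interval $I$ of values of $\arg s$ such that $D\ne0$ on $I$, and a continuous branch of $\arg D$ takes both values $3\pi/2\pm\epsilon$ there.

Fix $|s|$ small. In the rectangle $I\times[-\lambda_0,\lambda_0]$, the set $\partial O$ separates the top from the bottom. So it contains a connected set $\Sigma$ joining the other two sides.

On $\Sigma$, (11) implies $\operatorname{Re}(A_+\overline{A_-})=0$ and $\operatorname{Im}A_\pm\le0$. Hence $A_+$ and $-iA_-$ are nonnegative multiples of a unit number $N$ in the closed third quadrant. Apply (10) at $X_+$ with $e=i\bar N\Delta/|\Delta|$, and at $X_-$ with $e=\bar N\Delta/|\Delta|$. Adding the two inequalities and using (9) gives
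$$\operatorname{Re}(D\bar N^2)\ge-o(1).\tag{12}$$

If $A_+=A_-=0$, then (12) holds for every unit $N$, which is impossible for small $s$. So $N=(A_+-iA_-)/|A_+-iA_-|$ is continuous on $\Sigma$, with $\arg N^2\in[0,\pi]$.

The continuous function $\arg D-\arg N^2$ is at most $3\pi/2-\epsilon$ at one point of $\Sigma$, and at least $\pi/2+\epsilon$ at another. It therefore takes a value in $[\pi/2+\epsilon,3\pi/2-\epsilon]$. At such a point $\operatorname{Re}(D\bar N^2)\le-|D|\sin\epsilon$. This contradicts (12). ∎

## 6. Small semicircles and horoballs

The idea behind Theorems C and D is that, while one part of a surface moves along a geodesic, the rest can move along an arbitrarily small semicircle.

For $\zeta$ in the upper half-plane $\mathbb H$, let $L_\zeta$ act on meromorphic quadratic differentials by postcomposing natural coordinates with $x+iy\mapsto x+\zeta y$. Write $\phi^\theta=L_{ie^{i\theta}}\phi$ for $|\theta|<\pi/2$. If $\phi$ is integrable, then $\zeta\mapsto L_\zeta\phi$ gives a Teichmüller disc, and $\theta\mapsto\phi^\theta$ traces a geodesic.

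These operations are continuous in $\phi$. Indeed, their Beltrami coefficients are constant multiples of $\bar\phi/|\phi|$, and bounded almost everywhere convergence of coefficients implies convergence of normalized quasiconformal maps.

### 6.1 Horizontal differentials

We use two types of differential on a compact surface $x$ with marked points.

- **Type II.** There are one or two marked points, and $\phi=(-\frac1{4\pi^2}z^{-2}+\cdots)dz^2$ at each. Put $\Pi(\phi)=x$, a point of Teichmüller space.
- **Type III.** At one marked point $p$ we have $\phi=(e^cz^{-3}+\cdots)dz^2$, and the other marked points are at most simple poles. Here $z$ is a fixed local coordinate varying holomorphically with $x$. The logarithm $c$ is part of the data and is continued along paths. Put $\Pi(\phi)=(x,c)$.

Each $L_\zeta$ preserves both types.

Call $\phi$ *horizontal* if it is obtained by gluing half-infinite cylinders (type II), or one upper half-plane (type III), along a horizontal metric ribbon graph. The vertices are the zeros and the remaining marked points. In type III the graph also has one infinite leg. A horizontal differential is fixed by every $L_\zeta$, because $L_\zeta$ preserves the upper half-plane and fixes its boundary pointwise.

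A horizontal differential of type III is *generic* if its marked vertices are univalent and its other vertices are trivalent.

Fix the marked graph, and let $u=(u_e)$ be the lengths of its finite edges. Shearing the vertical half-strips over the edges replaces $u_e$ by $u_e+iv_e$. In type II we require the sum around each cylinder to remain $1$. This gives a holomorphic family of differentials, and we write $\Pi(u+iv)$ for its image. For small $v$, the operation $\phi\mapsto\phi^\theta$ is
$$u+iv\longmapsto u+ie^{i\theta}v.$$

**Lemma 3.** *At a horizontal differential of type II, or a generic one of type III, $d\Pi$ is injective on real vectors.*

*Proof.* Suppose $v$ is real and $d\Pi(v)=0$. Then the variation $\dot\phi$ is a quadratic differential on $x$. Its order is at least $m-1$ at a zero of $\phi$ of order $m$. It is at least $-1$ at simple and double poles of $\phi$, and at least $-2$ at a triple pole.

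So $\dot\phi/(2\sqrt\phi)$ is a holomorphic form on the compact double cover defined by $\sqrt\phi$. Its integrals along lifted edges are $\pm v_e$. The lifted graph carries all the homology, so all its periods are real. Hence the form vanishes, and $v=0$. ∎

**Lemma 4 (contraction).** *Suppose $d\Pi$ maps real vectors isomorphically onto the tangent space at $\Pi(u_0)$. Then $\Pi(u_0)$ has a neighbourhood $U$ in a holomorphic chart with the following property. Let $\ell\in(0,\pi/2)$, and let $\epsilon>0$ be sufficiently small in terms of $\ell$. For all $z,o\in U$ there is $\phi$, within $O(\epsilon)$ of a horizontal differential, with*
$$\Pi(\phi)=z,\qquad|\Pi(\phi^{\pm\ell})-o|\le\big(1-\tfrac\epsilon2(1-\cos\ell)\big)|z-o|.$$

*Proof.* Write $z=\Pi(u_1)$ with $u_1$ real. Choose a real $v$ with $d\Pi_{u_1}(iv)=\epsilon(z-o)$. The implicit function theorem gives a real $u=u_1+O(|v|)$ with $\Pi(u+iv)=z$. Then
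$$\Pi(u+ie^{\pm i\ell}v)-o=\big(1+\epsilon(e^{\pm i\ell}-1)\big)(z-o)+O(\epsilon^2|z-o|^2).\qquad∎$$

**Lemma 5.** *Let $T$ be the Teichmüller space of a surface of positive genus with one or two marked points. Let $W\subset T$ be nonempty and open. Suppose that $\{\zeta:\Pi(L_\zeta\phi)\in W\}$ is hyperbolically convex for every $\phi$ of type II. Then $W=T$.*

*Proof.* By Strebel's theorem, each point of $T$ carries a unique horizontal differential of type II. It depends continuously on the point, and the edge lengths give a polyhedral cell decomposition of $T$ ([St], [ACG, Ch. XVIII]). Since $T$ is a connected manifold, the top-dimensional cells are dense and are connected through cells of codimension one.

*A top cell that meets $W$ lies in $W$.* Otherwise the cell contains a coordinate ball in $W$ with a boundary point $z\notin W$. We may take this ball as small as we like while keeping $z$ on its boundary. Apply Lemmas 3 and 4 with $o$ its centre. They give an arc $\Pi(\phi^\theta)$ through $z$ with both ends in the ball. So $z\in W$, a contradiction.

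*If a top cell $\sigma$ lies in $W$, so do the adjacent top cells.* Let $u$ lie in a codimension-one face $\sigma'$, and let $v$ be small and tangent to $\sigma'$. Choose $u_j\in\sigma$ tending to $u$. Then $u_j\pm v\in\sigma$ for large $j$.

As $\theta\to\pm\pi/2$, the arc $\Pi(u_j+ie^{i\theta}v)$ tends to $\Pi(u_j\mp v)\in W$. Hence $\Pi(u_j+iv)\in W$. The shears defining these points are trivial over the collapsing edges, so their Beltrami coefficients converge boundedly almost everywhere. Thus $\Pi(u+iv)\in\overline W$.

By Lemma 3, $d\Pi$ maps the real tangent space of $\sigma'$ onto a real hyperplane. So $\Pi$ is a submersion on the complexification of $\sigma'$, and the points $\Pi(u+iv)$ fill a neighbourhood of the face. Therefore $W$ meets the adjacent top cell, and so contains it.

*Conclusion.* We have shown that $W$ is dense. It is also convex in $T$: if $\psi\ne0$ is integrable, the discs of the type II differentials $\phi+R\psi$ converge to the Teichmüller disc of $\psi$ as $R\to\infty$, and $W$ is open.

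Finally, a convex set containing a dense open set is everything. Indeed, geodesic reflection in any point $z$ is a homeomorphism, so the dense open set meets its reflection. Thus $z$ is the midpoint of two of its points. ∎

### 6.2 Convex sets near a pinched curve

For an essential simple closed curve $\gamma$, let $\mathcal T_\gamma$ be the stratum of augmented Teichmüller space where exactly $\gamma$ is pinched. For $C\subset\mathcal T$, let $W_\gamma(C)$ be the set of points of $\mathcal T_\gamma$ having a neighbourhood $U$ with $U\cap\mathcal T\subset C$.

**Proposition 6.** *If $C$ is convex, then $W_\gamma(C)$ is empty or is all of $\mathcal T_\gamma$.*

*Proof.* Let $\phi$ be of type II on each component of $x\in\mathcal T_\gamma$, and let $Z_j\in\mathcal T$ tend to $x$. The bundle of quadratic differentials extends over stable curves, with fibre the differentials having at most double poles with matching leading coefficients at the node [HK]. So there are holomorphic $\phi_j$ on $Z_j$ converging to $\phi$.

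This convergence is realized by marking-preserving embeddings of an exhaustion of the punctured surface $x$, with dilatation tending to $1$. After applying $L_\zeta$, the same embeddings are uniformly quasiconformal, and their coefficients tend to $0$ almost everywhere. So the surfaces underlying $L_\zeta\phi_j$ converge to the surface underlying $L_\zeta\phi$.

Suppose $i$ lies on a geodesic segment $[\zeta_1,\zeta_2]\subset\mathbb H$, and both $L_{\zeta_1}\phi$ and $L_{\zeta_2}\phi$ lie over $W_\gamma(C)$. Then, for large $j$, the point $Z_j$ lies between two points of $C$. Since the sequence was arbitrary, $x\in W_\gamma(C)$. The maps $L_\zeta$ form a group acting transitively on $\mathbb H$, so the same holds with any point in place of $i$.

If $\gamma$ is nonseparating, Lemma 5 now applies. If $\gamma$ separates, apply it to one factor of $\mathcal T_\gamma$ at a time, using a horizontal differential to hold the other factor fixed. ∎

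### Proof of Theorem C

Suppose a convex set $C$ satisfies $\{E_F<c\}\subset C\subset\{E_F\le c'\}$.

By the classification of orbit closures [LM, Theorem 1.2], the closure of the mapping class group orbit of any nonzero measured foliation contains a nonzero weighted multicurve. Choose mapping classes $f_j$ such that $f_jF$ tends to such a multicurve $F_\infty$. The set $C'=\bigcup_N\bigcap_{j\ge N}f_jC$ is convex, and
$$\{E_{F_\infty}<c\}\subset C'\subset\{E_{F_\infty}\le c'\}.$$

Extend the support of $F_\infty$ to a pants decomposition. Let $\alpha$ be a component of $F_\infty$, of weight $a$, and let $\gamma\ne\alpha$ be another pants curve. By the collar lemma, $C'$ contains every surface on which all the pants curves are sufficiently short. So $W_\gamma(C')$ is nonempty, and Proposition 6 gives $W_\gamma(C')=\mathcal T_\gamma$.

The hyperbolic length $\ell_\alpha$ is continuous up to $\mathcal T_\gamma$ and unbounded there. It is therefore unbounded on $C'$. This contradicts $E_{F_\infty}\ge a^2\ell_\alpha^2/(4\pi(g-1))$. ∎

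## 7. Proof of Theorem D

We cut the surface into many pieces. Each piece in turn moves a short distance along a geodesic while the others contract by Lemma 4. With enough pieces, the contractions outweigh the displacements.

### 7.1 Horizontal differentials of type III

The next lemma is a variant of the existence theorems for half-plane differentials of Gupta and Gupta–Wolf [Gu, GW]. We include a proof.

**Lemma 7.** *Every $(x,c)$ is the image under $\Pi$ of a horizontal differential of type III. Almost every $(x,c)$ is the image of a generic one, and Lemma 4 applies at every generic one.*

*Proof.* Add a marked point $p'$ at $z=\epsilon$, where $\arg\epsilon=\operatorname{Im}c$. Strebel's theorem [St, §23] gives a differential $\phi_\epsilon$ consisting of one half-infinite cylinder about $p$, glued along a connected graph containing all other marked points. Near $p$,
$$\phi_\epsilon=\frac{a_\epsilon(z)}{z^2(z-\epsilon)}dz^2,\qquad\arg a_\epsilon(0)=\arg\epsilon.$$
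After positive rescaling, a subsequence converges as $\epsilon\to0$ to some $\phi\ne0$ with a pole of order at most three at $p$.

The flat distance to the graph vanishes somewhere on every small circle about $p$ enclosing $p'$. So, along a further subsequence, it converges to a subharmonic function $y\ge0$ on $x\setminus\{p\}$. Locally $y=|\operatorname{Im}w|$ for a natural coordinate $w$ of $\phi$. It vanishes at all zeros and remaining marked points, and somewhere on every small circle about $p$.

If the pole had order at most one, $y$ would be bounded and hence constant. If it had order two, then $y=|\operatorname{Im}(a\log z)+b|$ in a suitable coordinate. Single-valuedness would force $a$ to be imaginary, and so $y\to\infty$ at $p$. Both cases are impossible. So the order is three, and a positive rescaling makes the leading coefficient $e^c$.

For large $R$, the set $\{y>R\}$ is a half-plane. There are no singularities in $\{y>0\}$, so the vertical flow shows that $\{y>0\}$ is a half-plane too. Thus $\phi$ is horizontal.

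Suppose $x$ has genus $h$ and $k$ marked points besides $p$. By Euler's formula, the graph has at most $6h-2+2k$ finite edges, with equality exactly when it is generic. This number is the real dimension of the space of pairs $(x,c)$. There are countably many marked graphs, so the nongeneric ones cover a null set. Lemma 3 gives the last assertion. ∎

We also need a way to change $\operatorname{Im}c$ at an arbitrary point $(x,c)$. For small real $\alpha$, choose a horizontal $\psi$ over $(x,c-2i\alpha)$ and put $\phi=e^{2i\alpha}\psi$. Then $\phi^\theta=(\cos\alpha+ie^{i\theta}\sin\alpha)^2\psi$, so
$$\Pi(\phi)=(x,c),\qquad\Pi(\phi^{\pm\ell})=\big(x,\ c+2i\alpha(e^{\pm i\ell}-1)+O(\alpha^2)\big).\tag{13}$$
At both ends, $\operatorname{Im}c$ changes by $-2\alpha(1-\cos\ell)+O(\alpha^2)$.

### 7.2 Limits of geodesic segments

Write $g=2n+h$ with $h\in\{0,1\}$. Choose curves $\gamma_1,\dots,\gamma_n$ cutting off disjoint pieces of genus two. Pinching them leaves surfaces $x_i\in\mathcal T_{2,1}$, attached at points $p_i$ of a central surface $x_0\in\mathcal T_{h,n}$.

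Work in coordinate balls $V\subset\mathcal T_{2,1}$ and $V_0\subset\mathcal T_{h,n}$, with holomorphically varying local coordinates at the marked points. The choices for $V$ are independent of $n$. Put
$$\mathcal Z=V_0\times(V\times\mathbb C)^n,\qquad Z=(x_0,z_1,\dots,z_n),\qquad z_i=(x_i,s_i).$$
When all $\operatorname{Re}s_i$ are very negative, plumbing by $zz'=e^{s_i}$ sends $Z$ to a point of $\mathcal T$, which we also call $Z$.

Let $\mathbb C^n$ act by translating the $s_i$, and let $\mathbf e_k$ be its standard basis. Translation by $2\pi i\mathbf e_k$ is a Dehn twist about $\gamma_k$. For $\sigma\in\mathbb R^n$, we write $\sigma\le-\Lambda$ if every entry is at most $-\Lambda$.

We use two standard properties of plumbing ([ACG, Chs. XI, XV], [HK]).

- The parameters $x_i$ and $t_i=e^{s_i}$ are coordinates on the universal deformation of the nodal surface. They describe augmented Teichmüller space locally, modulo these Dehn twists.
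- Using other holomorphically varying local coordinates with the same first derivatives changes all $x_i,s_i$ by $O(\max|t_j|)$. Indeed, the classifying map is holomorphic, is the identity at $t=0$, and multiplies each $t_i$ by a unit equal to $1$ at $t=0$.

For $1\le j\le n$, a *$j$-datum* consists of the following differentials, together with logarithms of their leading coefficients.

| Surface | Poles | Logarithms |
|---|---|---|
| $x_j$ | a simple pole | $r_j$ |
| $x_0$ | a triple pole at $p_j$, and simple poles at $p_i$ for $i\ne j$ | $c_0$, and $r_i$ |
| $x_i$, $i\ne 0,j$ | a triple pole | $c_i$ |

Its *position* is the point $Z\in\mathcal Z$ with $s_j=c_0-r_j$ and $s_i=c_i-r_i$ for $i\ne j$. The position map is a holomorphic submersion, because the differentials extend to nearby surfaces and can be rescaled independently.

Apply $\phi\mapsto\phi^\theta$ to all parts of a datum, for $|\theta|\le\ell$, and assume the positions stay in $\mathcal Z$. The positions $Z,Z^+,Z^-$ at $\theta=0,\ell,-\ell$ form a *move* from $Z$ to $Z^\pm$. Positive rescaling commutes with $L_\zeta$, so the set of moves is invariant under translation by $\mathbb R^n$.

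For an open set $O\subset\mathcal Z$, put $O_0=O$. Obtain $O_{m+1}$ by adding to $O_m$ every point that has a move with both ends in $O_m$. These sets are open, because the position map is a submersion. Put $\widehat O=\bigcup O_m$.

**Lemma 8.** *For every compact $B\subset\widehat O$ there are a compact $B'\subset O$ and a number $\Lambda$ such that, for all $\sigma\le-\Lambda$, the convex hull of $B'+\sigma$ contains $B+\sigma$.*

*Proof.* Take a move, and rescale its datum by positive numbers so that its position is $Z+\sigma$.

A neighbourhood of a simple pole is isometric to a neighbourhood of the apex of the cone $\mathbb C/\pm1$. A neighbourhood of a triple pole is isometric to a neighbourhood of infinity in the same cone. When $\sigma$ is very negative, the two neighbourhoods at each node overlap in an annulus. Gluing along these annuli gives a holomorphic quadratic differential on a closed surface. This gluing commutes with $\phi\mapsto\phi^\theta$, so the glued surfaces trace a Teichmüller segment.

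Choose local coordinates tangent to the fixed ones in which the differentials at a node are exactly $e^rz^{-1}dz^2$ and $e^cz'^{-3}dz'^2$. The gluing is then $zz'=e^{c-r}$. So the plumbing coordinates of each glued surface differ from the position of its datum by $o(1)$ as $\max\sigma_i\to-\infty$, locally uniformly in the datum.

Restrict to a local holomorphic section of the position map. The coordinates of the glued surface, minus $\sigma$, define a holomorphic map that tends uniformly to the identity near $Z$. Its image therefore contains a fixed neighbourhood of $Z$.

Consequently, given neighbourhoods $U^\pm$ of $Z^\pm$, there are a neighbourhood $U$ of $Z$ and a number $\Lambda$ such that, for $\sigma\le-\Lambda$, every point of $U+\sigma$ lies on a segment from $U^-+\sigma$ to $U^++\sigma$. The lemma follows by compactness and induction on $m$. ∎

### 7.3 A box whose hull contains a larger box

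We choose constants in the following order. The first three choices are independent of $n$.

1. By Lemma 7, choose $z_*=(x_*,c_*)\in V\times\mathbb C$ and $\rho\in(0,1)$ such that Lemma 4 applies on the ball $B(z_*,6\rho)$.

2. Choose $\ell>0$ with the following property. For all $x$ with $|x-x_*|\le5\rho$ and all $r\in\mathbb C$, some differential on $x$ has a simple pole with coefficient $e^r$, and its pair $(x,r)$ moves by less than $\rho/4$ for $|\theta|\le\ell$. Such differentials exist by Riemann–Roch. The choice is uniform because $r$ matters only modulo $\mathbb R+2\pi i\mathbb Z$.

3. Choose $\delta>0$ such that Lemma 4 contracts by the factor $1-\delta$. Require also that (13) can change $\operatorname{Im}c$ in either prescribed direction, by an amount in $[\delta,\rho]$ at both ends.

4. Let $n$ be any integer so large that
$$n\ge3,\qquad(1-\delta)^{(n-1)\rho/2\pi}<\tfrac18,\qquad(n-1)\delta>2\pi.$$

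By Lemma 7 and Fubini's theorem, some $o_0\in V_0$ carries, for every $j$, a generic horizontal differential with its triple pole at $p_j$. Extend these differentials to nearby $x_0$, keeping them horizontal with $c_0$ fixed. Let $r_{ij}(x_0)$ be the logarithm of the coefficient at $p_i$ of the $j$-th one.

For each $i$, averaging over the circle gives an angle $\theta_i$ such that $\operatorname{Im}r_{ij}(o_0)$ is within $\rho/2$ of $\theta_i$, modulo $2\pi$, for at least $(n-1)\rho/2\pi$ indices $j\ne i$. Call these indices *good for $i$*.

Choose $\rho_0>0$ so small that, on $|x_0-o_0|\le\rho_0$, each $r_{ij}$ stays within $\rho/2$ of its value at $o_0$, and Lemma 4 applies to the central differentials. Put $o_i=(x_*,c_*-\sqrt{-1}\,\theta_i)$, and define compact boxes
$$A_R=\{Z:\ |x_0-o_0|\le\rho_0,\ \ |z_i-o_i|\le R\rho\ \text{ for }1\le i\le n\}.$$

Consider $j$-data that use the $j$-th horizontal differential on $x_0$. In the resulting *$j$-moves*, $x_0$, $c_0$ and the $r_i$ with $i\ne j$ are fixed. While all $|x_i-x_*|\le 4\rho$, we can arrange the following simultaneously.

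- The coordinate $z_j$ moves by less than $\rho/4$.
- Each $z_i$ with $i\ne j$ can be held fixed, by Lemma 7, or changed as in (13).
- If $j$ is good for $i$ and $|z_i-o_i|\le4\rho$, then $|z_i-o_i|$ can instead be contracted by $1-\delta$ at both ends.

For the last assertion, translate $z_i$ and $o_i$ by $(0,r_{ij}(x_0))$. Modulo $\mathbb R+2\pi i\mathbb Z$ in the last coordinate, both then lie in $B(z_*,6\rho)$, so Lemma 4 applies.

**Lemma 9.** *Let $O$ be the interior of $A_1$.*

*(a) $A_3\subset\widehat O$.*

*(b) $A_1+i\theta\mathbf e_k\subset\widehat{O+\mathbb R^n}$ for every $k$ and all $|\theta|\le2\pi$.*

*Proof.* (a) Start at a point of $A_3$. First make a move that applies Lemma 4 to the central piece, with a very small angle and a very small $\epsilon$. At both ends $|x_0-o_0|<\rho_0$, and we can ensure that each $z_i$ has moved by less than $\rho/4$.

Next, for $j=1,\dots,n$ in turn, make a $j$-move from every point obtained at the previous step. Contract $z_i$ if $j$ is good for $i$, and otherwise hold $z_i$ fixed for $i\neq j$.

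During these $n$ steps, each $z_i$ is displaced once, by less than $\rho/4$, and is contracted at least $(n-1)\rho/2\pi$ times. So $|z_i-o_i|<4\rho$ throughout. At the end,
$$|z_i-o_i|<\tfrac18\cdot4\rho+\tfrac14\rho<\rho.$$
All final points therefore lie in $O$.

(b) As long as the imaginary parts of the last coordinates of $z_k$ and $o_k$ differ by more than $\rho$, make a $j$-move with a new index $j\ne k$. Use (13) to reduce this difference, and hold the coordinates other than $z_j,z_k$ fixed. Since $(n-1)\delta>2\pi$, there are enough indices. All final points lie in $A_3+\mathbb R^n$, so (a) completes the proof. ∎

Take $\Lambda$ from Lemma 8 applied to Lemma 9(a), and put
$$\mathcal A=\bigcup_{\sigma\le-\Lambda}(A_1+\sigma)\subset\mathcal T.$$

**Lemma 10.** *If a convex set $C$ contains $A_1+\sigma$ for one $\sigma\le-\Lambda$, then $C\supset\mathcal A$, and $W_{\gamma_k}(C)=\mathcal T_{\gamma_k}$ for every $k$.*

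*Proof.* The set $C$ contains $A_3+\sigma$. Hence it contains $A_1+\sigma'$ whenever $\|\sigma'-\sigma\|_\infty\le2\rho$. Iterating gives $C\supset\mathcal A$.

By Lemmas 8 and 9(b), there is $\Lambda'\ge\Lambda$ such that every convex set containing $\mathcal A$ contains
$$A_1+\sigma+i\theta\mathbf e_k\qquad(\sigma\le-\Lambda',\ |\theta|\le2\pi).$$
Take $\theta=\pm2\pi$. By the first paragraph, the images of $C$ under the Dehn twist about $\gamma_k$ and its inverse also contain $\mathcal A$. By induction, $C$ contains the displayed sets for all real $\theta$.

Thus $C$ contains all points with $|e^{s_k}|$ small and the other coordinates in a fixed open set. So $W_{\gamma_k}(C)\ne\emptyset$, and Proposition 6 applies. ∎

### 7.4 End of the proof

*The box lies in the hull of a finite set.* In a holomorphic chart, a geodesic segment of length $O(\epsilon)$, parametrized proportionally to length, differs from affine interpolation by $O(\epsilon^2)$. This follows from Cauchy estimates on Teichmüller discs.

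Take the vertices of a cube of side $\epsilon$, and interpolate geodesically in one coordinate after another. This gives a continuous map from the cube into the hull of its vertices, within $O(\epsilon^2)$ of the identity. By Brouwer's theorem, its image contains a neighbourhood of the centre. So every compact set lies in the hull of a finite set.

Choose a finite set whose hull $C$ contains some $A_1+\sigma$ with $\sigma\le-\Lambda$. Then $C\supset\mathcal A$.

*The hull contains every mapping class translate of $\mathcal A$.* Suppose $C\supset f\mathcal A$, and let $f'$ be a mapping class preserving $\gamma_k$. By Lemma 10, the convex set $C'=(ff')^{-1}C$ satisfies $W_{\gamma_k}(C')=\mathcal T_{\gamma_k}$.

Fix $\sigma_i=-\Lambda$ for $i\ne k$, and let $\sigma_k\to-\infty$. The sets $A_1+\sigma$ converge to a compact subset of $\mathcal T_{\gamma_k}$, so they eventually lie in $C'$. Lemma 10 gives $C\supset ff'\mathcal A$.

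The stabilizers of $\gamma_1$ and $\gamma_2$ generate the mapping class group. To see this, arrange these curves to cut off the first two and the last two handles. Each curve in Lickorish's generating set [FM, Ch. 4] then misses at least one of them. So $C$ contains every translate of $\mathcal A$.

*The hull is everything.* The Teichmüller geodesic flow over moduli space is ergodic for a finite measure of full support [Ma, V]. So a dense set of points of $\mathcal T$ lie on segments with both endpoints in translates of the interior of $\mathcal A$. The set of such points is open and lies in $C$. By the reflection argument at the end of Lemma 5, $C=\mathcal T$.

Finally, a geodesically convex function is bounded above on $C$ by its maximum on the finite set. A convex function on $\mathbb R$ that is bounded above is constant. Any two points of $\mathcal T$ lie on a complete geodesic, so the function is constant. ∎

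## References

[ACG] E. Arbarello, M. Cornalba, P. Griffiths, *Geometry of Algebraic Curves II*, Springer, 2011.

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.

[FR] M. Fortier Bourque, K. Rafi, *Non-convex balls in the Teichmüller metric*, J. Differential Geom. 110 (2018); arXiv:1606.05170.

[GL] F. Gardiner, N. Lakic, *Quasiconformal Teichmüller Theory*, AMS, 2000.

[Gu] S. Gupta, *Meromorphic quadratic differentials with half-plane structures*, arXiv:1301.0332.

[GW] S. Gupta, M. Wolf, *Quadratic differentials, half-plane structures, and harmonic maps to graphs*, arXiv:1505.02939.

[HK] J. Hubbard, S. Koch, *An analytic construction of the Deligne–Mumford compactification of the moduli space of curves*, J. Differential Geom. 98 (2014).

[Ke] S. Kerckhoff, *The asymptotic geometry of Teichmüller space*, Topology 19 (1980).

[KWZ] I. Kim, X. Wan, G. Zhang, *Quasi-convexity of energy functions along Teichmüller geodesics*, arXiv:2608.30752.

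[LM] E. Lindenstrauss, M. Mirzakhani, *Ergodic theory of the space of measured laminations*, IMRN (2008), rnm126.

[LR] A. Lenzhen, K. Rafi, *Length of a curve is quasi-convex along a Teichmüller geodesic*, J. Differential Geom. 88 (2011).

[Ma] H. Masur, *Interval exchange transformations and measured foliations*, Ann. of Math. 115 (1982).

[Mi] Y. Minsky, *Teichmüller geodesics and ends of hyperbolic 3-manifolds*, Topology 32 (1993).

[MSS] V. Marković, N. Sagman, P. Smillie, *Unstable minimal surfaces in $\mathbb R^n$ and in products of hyperbolic surfaces*, arXiv:2206.02938.

[S] N. Sagman, *Non-convexity of extremal length*, arXiv:2303.04471.

[St] K. Strebel, *Quadratic Differentials*, Springer, 1984.

[V] W. Veech, *The Teichmüller geodesic flow*, Ann. of Math. 124 (1986).
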